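\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Dispersion for a Dirac comb]{Dispersion for the Schr\"odinger equation with a Dirac comb and with periodic measure potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Schr\"odinger equation on the line with a periodic array of Dirac delta potentials, the Kronig--Penney model. We prove that the propagator at time $t$ is bounded from $L^1$ to $L^\infty$ if and only if the continued fraction of $\pi|t|/2$ satisfies a condition of Brjuno type. Thus the propagator is unbounded on a dense set of times and bounded at almost every time. The result follows from a formula for the kernel which holds for every periodic measure. This formula also extends the dispersion inequality known for smooth periodic potentials to all potentials in $L^{1+\delta}_{\rm loc}$, and shows that it can fail in $L^1_{\rm loc}$. The proof compares the numerator and the denominator of the resolvent near each spectral gap.
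\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is dispersion for the Schr\"odinger equation with infinitely many equally spaced Dirac delta potentials, and more generally with a periodic measure as potential.

We recall that the free group on the line is unitary in $L^2$ and satisfies
\begin{equation}\label{free}
\|e^{it\partial_x^2}u_0\|_{L^\infty(\R)}\le C|t|^{-1/2}\|u_0\|_{L^1(\R)},\qquad t\ne0.
\end{equation}
These two facts imply the Strichartz estimates on which the nonlinear theory rests.

We begin with the Kronig--Penney Hamiltonian \cite[Ch.~III.2]{AGHH}
\begin{equation}\label{comb}
H_\alpha=-\partial_x^2+\alpha\sum_{j\in\Z}\delta(x-j),\qquad \alpha\in\R\setminus\{0\}.
\end{equation}
For finitely many delta potentials, Banica and Ignat \cite{BI} proved \eqref{free} on the continuous spectrum under a non-resonance condition. Duboscq, Durand-Simonnet and Le Coz \cite{DDL} recently treated infinite arrays with strengths in a weighted $\ell^1$ space. For periodic potentials the expected inequality is
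\begin{equation}\label{disp}
\|e^{-itH}\|_{L^1\to L^\infty}\le C\big(|t|^{-1/2}+|t|^{-1/3}\big),\qquad t\neq0,
\end{equation}
where the second term comes from the inflection points of the band functions. It was obtained for finite gap potentials by Firsova \cite{Fi} (see also \cite{Cai,Ko1}) and for smooth potentials by Cuccagna \cite{Cu}. Ammari and Sabri \cite{AS} proved decay at the rate $|t|^{-3/2}$ on regular metric trees with equal $\delta$-couplings. The case of degree two, which contains \eqref{comb}, is left aside there, and the results they list for it assume $\alpha=0$ \cite[\S1.2]{AS}. To our recollection, estimates for a single band of \eqref{comb} were obtained by M.~Kaminaga and T.~Mine; we have not been able to consult that work. We know of no result that decides whether \eqref{disp} holds for the full group $e^{-itH_\alpha}$. The difficulty is that the gaps of $H_\alpha$ do not shrink at high energy.

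The answer depends on the arithmetic nature of $t$. If $\theta$ is irrational and $q_j$ are the denominators of its convergents, we set
$$\mathcal B(\theta)=\sum_{j\ge0}\frac{\log q_{j+1}}{\sqrt{q_j}},$$
and we set $\mathcal B(\theta)=\infty$ if $\theta$ is rational. We write $\langle t\rangle=1+|t|$.

\begin{theo}\label{thm-comb}
Let $\alpha\ne0$ and $t\ne0$. The operator $e^{-itH_\alpha}$ is bounded from $L^1(\R)$ to $L^\infty(\R)$ if and only if $\mathcal B(\pi|t|/2)<\infty$. Moreover, with $C$ depending only on $\alpha$,
\begin{equation}\label{combbound}
\|e^{-itH_\alpha}\|_{L^1\to L^\infty}\le C\Big(|t|^{-1/2}+|t|^{-1/3}+\langle t\rangle^{-1/2}\,\mathcal B(\pi|t|/2)\Big).
\end{equation}
\end{theo}

In particular \eqref{disp} is false for \eqref{comb}, however weak the coupling and however short the time interval. The exceptional times do not depend on $\alpha$. They form a residual set of Hausdorff dimension zero, since $\mathcal B$ is infinite only at rational and Liouville numbers.

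Our general setting is that of a real $1$-periodic Radon measure $V$. The operator $H=-\partial_x^2+V$ is defined by the form $\int|u'|^2dx+\int|u|^2dV$ on $H^1(\R)$, and
$$V_n=\int_{[0,1)}e^{-2\pi in\xi}\,dV(\xi).$$
For the comb, $V_n=\alpha$ for all $n$. Let $K_t$ be the kernel of $e^{-itH}$. Since $K_{-t}=\overline{K_t}$, it is enough to consider $t>0$. The main result of the paper is the following, where $J_0,J_1$ are the Bessel functions.

\begin{theo}\label{thm-main}
For $t>0$ let $N$ be the smallest power of $2$ not less than $(1+|x-y|)(t^2+t^{-1})$, and define, with convergence in $L^2_{\rm loc}(\R^2)$,
\begin{equation}\label{S}
\begin{split}
S_t(x,y)=-\frac{e^{-itV_0}}{4\pi}\sum_{|n|>N}\frac{e^{-i\pi^2n^2t}}{|n|}\Big(&iV_nJ_0(t|V_n|)\,e^{i\pi n(x+y)}\\
&+|V_n|J_1(t|V_n|)\,e^{i\pi n(x-y)}\Big).
\end{split}
\end{equation}
There is a constant $C$, depending only on $V$, such that
$$\|K_t-S_t\|_{L^\infty(\R^2)}\le C\big(t^{-1/2}+t^{-1/3}\big),\qquad t>0.$$
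\end{theo}

This locates the regularity needed for the classical inequality.

\begin{theo}\label{thm-reg}
{\rm (i)} If $\sum_{n\ge1}|V_n|^{2/3}/n<\infty$, then \eqref{disp} holds. This is the case if, for some $\delta>0$, $|V|(I)\le C|I|^\delta$ for all intervals $I$ of length at most $1$, and in particular if $V\in L^{1+\delta}_{\rm loc}$.

{\rm (ii)} If $V$ has an atom, then $e^{-itH}$ is unbounded from $L^1$ to $L^\infty$ whenever $\pi t$ is a nonzero rational number.

{\rm (iii)} There is a periodic $V\in L^1_{\rm loc}$ for which $e^{-itH}$ is unbounded from $L^1$ to $L^\infty$ at $t=2/\pi$.
\end{theo}

The proof of Theorem \ref{thm-main} has points in common with the method of \cite{BI}. There the resolvent is a quotient of determinants, built by adding one delta at a time. Each step acts on a ratio of determinants by a M\"obius map which keeps it in the unit disc, and this controls the denominator away from the threshold. At the threshold the numerator vanishes to the same order as the denominator. The quotient is then an amplitude of bounded variation in an oscillatory integral.

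For a periodic potential all the steps are the same map. Its derivative at the attracting fixed point is $e^{2ip}$, where $p$ is the quasimomentum, so the contraction property becomes $\Im p>0$. There are now infinitely many thresholds, and the numerator vanishes at each of them only up to the width of the gap. The remainders are of size $1/n$ and add up to the series \eqref{S}. We use the Marchenko--Ostrovskii representation of $p$ \cite{MO}. Its application to the inflection points of band functions goes back to Korotyaev \cite{Ko1}; see \cite{Cu}, and \cite{DFY} for the discrete case.

Series like \eqref{S} are familiar from the Talbot effect on the circle \cite{ET}. For constant $V_n$ they are Hardy--Littlewood series, whose pointwise convergence has been studied by means of continued fractions in \cite{CU,RS}. What we need here is the criterion for boundedness in the space variable, which we prove in Section \ref{sec-arith}.

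Finally, the failure of \eqref{disp} disappears after integration in time.

\begin{theo}\label{thm-str}
For every periodic measure $V$, the operator $e^{-itH}$ is bounded from $L^1$ to $L^\infty$ for almost every $t$, and
\begin{equation}\label{str}
\Big(\sum_{j\in\Z}\|e^{-itH}u_0\|^6_{L^4((j,j+1),L^\infty(\R))}\Big)^{1/6}\le C\|u_0\|_{L^2(\R)}.
\end{equation}
\end{theo}

The paper is organized as follows. Section \ref{sec-prel} recalls Floquet theory. Theorem \ref{thm-main} is proved in Section \ref{sec-main}, and Theorems \ref{thm-reg} and \ref{thm-comb} in Section \ref{sec-arith}. The Appendix contains the proof of Theorem \ref{thm-str}.

\section{Preliminaries on periodic measure potentials}\label{sec-prel}

Constants depend only on $V$, and $f\asymp g$ means $cg\le f\le Cg$. Adding a constant to $V$ multiplies $K_t$ and $S_t$ by the same phase. We therefore assume $\inf\sigma(H)=0$.

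We consider continuous solutions of $-u''+uV=k^2u$, and $u'$ denotes the right derivative. Let $s(\cdot,y)$ be the solution with $u(y)=0$ and $u'(y)=1$. It is entire in $k$, and $s(x,y)=-s(y,x)=s(x+1,y+1)$. Iteration of the Volterra equation gives, for $0\le x-y\le2$,
\begin{align}
&|ks(x,y)|\le Ce^{|\Im k|(x-y)},\qquad k\in\mathbb C,\label{s0}\\
&ks(x,y)=\sin k(x-y)+\frac1k\int_y^x\sin k(x-\xi)\sin k(\xi-y)\,dV(\xi)+O(k^{-2}),\label{s1}
\end{align}
the second for real $k\ge1$.

For real $k\ne0$ we take $(u+u'/(ik),\,u-u'/(ik))$ as Cauchy data. The transfer matrix from $y$ to $y+1$ has the form
$$T=\begin{pmatrix}a&b\\ \bar b&\bar a\end{pmatrix},\qquad |a|^2-|b|^2=1.$$
The same iteration gives, uniformly in $y$ and for $k\ge1$,
\begin{equation}\label{ab}
\begin{split}
a&=e^{ik}\Big(1+\frac{V_0}{2ik}\Big)+O(k^{-2}),\\
|b|&=\frac1{2k}\Big|\int_{(y,y+1]}e^{-2ik(\xi-y)}dV(\xi)\Big|+O(k^{-2}).
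\end{split}
\end{equation}
The discriminant $\Delta=\Re a$ does not depend on $y$. It extends to an even entire function with $\Delta(k)=\cos k+O(e^{|\Im k|}/|k|)$, and for real $k\neq0$
\begin{equation}\label{disc}
\Delta^2-1=|b|^2-(\Im a)^2.
\end{equation}

We shall use the following standard facts, which hold for all periodic potentials in $H^{-1}_{\rm loc}$ \cite{HM,Ko2}. The spectrum is absolutely continuous and equals $\{k^2:k\in\R,\ |\Delta(k)|\le1\}$. The zeros of $1-\Delta^2$, counted with multiplicity, are real numbers $k_n^\pm=\pi n+o(1)$, $n\in\Z$, with $k_n^-\le k_n^+<k_{n+1}^-$ and $k_0^\pm=0$. We call $g_n=[k_n^-,k_n^+]$ the $n$th gap, and $(k_n^+,k_{n+1}^-)$ a band. If $n\ne0$ and $g_n$ is a point, then $T=(-1)^nI$ there. If $g_n$ is not a point, then $\Delta$ has exactly one critical point in it.

Let $\kappa_n$ be the centre of $g_n$ and $\eps_n$ its half-length.

\begin{lemma}\label{lem-gap}
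As $n\to+\infty$,
$$\kappa_n=\pi n+\frac{V_0}{2\pi n}+O(n^{-2}),\qquad \eps_n=\frac{|V_n|}{2\pi n}+O(n^{-2}).$$
\end{lemma}

\begin{proof}
By \eqref{disc}, the gaps are defined by $|\Im a|\le|b|$. By \eqref{ab}, this forces $k=\pi n+O(1/n)$ on $g_n$. For such $k$,
$$(-1)^n\Im a=k-\pi n-\frac{V_0}{2\pi n}+O(n^{-2}),\qquad |b|=\frac{|V_n|}{2\pi n}+O(n^{-2}).$$
Since $g_n$ is not empty, its endpoints are $\pi n+(V_0\pm|V_n|)/(2\pi n)+O(n^{-2})$.
\end{proof}

For $\Im k>0$ we have $k^2\notin\sigma(H)$, so exactly one Floquet multiplier lies in the unit disc. We write it as $e^{ip(k)}$, so that $\cos p=\Delta$. The function $p$ is holomorphic, has positive imaginary part, and is continuous up to the real axis. We normalize it by $p(0)=0$. Then $p$ is real and increasing on the bands, and $p=\pi n+i\gamma$ on $g_n$, where $\cosh\gamma=|\Delta|$. We put $\gamma=0$ on the bands. Since $\sinh\gamma\le|b|$, Lemma \ref{lem-gap} and \eqref{ab} give
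\begin{equation}\label{mass}
\eps_n+\max_{g_n}\gamma\le C\langle n\rangle^{-1},\qquad \int_{g_n}\gamma\le C\langle n\rangle^{-2}.
\end{equation}
The function $\gamma$ is even, $p(i\sigma)$ is purely imaginary, and $p(i\sigma)\sim i\sigma$ as $\sigma\to+\infty$. The Nevanlinna representation of $p$ is therefore
\begin{equation}\label{herg}
p(k)=k+\frac1\pi\int_\R\frac{\gamma(\tau)}{\tau-k}\,d\tau.
\end{equation}
This extends $p$ to $\Omega=\mathbb C\setminus\bigcup g_n$, with $p(\bar k)=\overline{p(k)}$. It also shows that
\begin{equation}\label{signs}
0\le|\Im p|-|\Im k|\le C\ \text{ in }\Omega,\qquad p'\ge1\ \text{ and }\ p'''\ge0\ \text{ on the bands}.
\end{equation}

\section{Proof of Theorem \ref{thm-main}}\label{sec-main}

\subsection{The structure of the resolvent}
By symmetry we take $x\ge y$. We write $r=x-y=m+\beta$, with $m$ an integer and $0\le\beta<1$, and $x_0=y+\beta$. For $\Im k>0$, the Floquet solution which decays at $+\infty$ and equals $1$ at $y$ takes at $x$ the value
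$$e^{imp}\,\frac{s(y+1,x_0)+e^{ip}s(x_0,y)}{s(y+1,y)}.$$
The solution decaying at $-\infty$ is obtained by changing $p$ into $-p$. Their Wronskian shows that the kernel $R_k$ of $(H-k^2)^{-1}$ satisfies $R_k(y,y)=is(y+1,y)/(2\sin p)$. Hence $kR_k(x,y)=\frac i2e^{irp}A(k)$, where
\begin{equation}\label{A}
A=e^{-i\beta p}\,\frac{ks(y+1,x_0)+e^{ip}ks(x_0,y)}{\sin p}
=e^{-i\beta p}\Big(\frac{F}{\sin p}+iks(x_0,y)\Big),
\end{equation}
and the numerator $F$ is the entire function
\begin{equation}\label{F}
F=\frac k2\big(s(x_0+1,y)-s(x_0-1,y)\big)=\frac k2\big(s(x_0+1,y)+s(y+1,x_0)\big).
\end{equation}
Here we used $s(x_0+1,y)+s(x_0-1,y)=2\Delta s(x_0,y)$. Formula \eqref{A} extends $A$ holomorphically to $\Omega$.

Let $c_n$ be the midpoint of the band $(k_n^+,k_{n+1}^-)$, and let $I_n=[c_{n-1},c_n]\supset g_n$. By Stone's formula, the kernel of $e^{-itH}\mathbf 1_{[0,c_\nu^2]}(H)$ is
\begin{equation}\label{stone}
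K_t^\nu(x,y)=\frac1{2\pi}\int_{-c_\nu}^{c_\nu}\mathcal F(k)\,dk,\qquad \mathcal F=e^{-itk^2+irp}A.
\end{equation}
Integrals along the real axis are always taken on the upper side of the gaps. With $k_*=r/(2t)\ge0$, we have off the real axis
\begin{equation}\label{mod}
|\mathcal F|=|A|\exp\Big(2t\,\Im k\,\Big(\Re k-k_*\frac{\Im p}{\Im k}\Big)\Big).
\end{equation}

\subsection{The denominator near a gap}
Fix $0<\delta<1$ such that the $2\delta$-neighbourhood of each $I_n$ meets no gap other than $g_n$. Let $U_n\subset\mathbb C$ be the $\delta$-neighbourhood of $I_n$. We put
$$w=\sqrt{(k-\kappa_n)^2-\eps_n^2},\qquad \rho=\operatorname{dist}(k,g_n)\le|w|,$$
with the branch that is holomorphic off $g_n$ and behaves like $k$ at infinity.

\begin{lemma}\label{lem-den}
There are functions $h,\eta$, holomorphic in $U_n$, such that
$$\sin p=(-1)^nwh,\qquad p=\pi n+w\eta,\qquad |h|+|h|^{-1}+|\eta|\le C.$$
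On $g_n$ we have $\gamma\asymp|w|$ and $h=1+O(\langle n\rangle^{-1})$. For $k\in I_n\setminus g_n$,
\begin{equation}\label{derp}
p'\asymp\frac{|w|+\eps_n}{|w|},\qquad |p''|\ge c\,\frac{\eps_n^2}{|w|^3}-\frac C{\langle n\rangle^{2}}.
\end{equation}
For non-real $k$ with $\Re k\in I_n$,
\begin{equation}\label{ratio}
1\le\frac{\Im p}{\Im k}\le1+C\Big(\frac{\eps_n^2}{\rho^2}+\frac1{\langle n\rangle^{2}}\Big).
\end{equation}
\end{lemma}

\begin{proof}
The function $(1-\Delta^2)/w^2$ is holomorphic and has no zero in $\overline{U_n}$. On $\partial U_n$ it equals $\sin^2(k-\pi n)/(k-\pi n)^2+O(\langle n\rangle^{-1})$, and by the maximum principle the same is true inside. We take for $h$ its square root that is positive on $I_n$. On $g_n$ we get $\sinh\gamma=|w|h$, so $\gamma\asymp|w|$.

The function $\eta=(p-\pi n)/w$ has the same boundary value $\gamma/|w|$ on both sides of $g_n$, and it is bounded near the endpoints. It is therefore holomorphic in $U_n$. On $\partial U_n$ it is bounded uniformly in $n$, by \eqref{herg}.

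We now use \eqref{herg}. By \eqref{mass}, the gaps other than $g_n$ contribute
$$O\Big(\sum_{l\ne n}\langle l\rangle^{-2}|n-l|^{-2}\Big)=O(\langle n\rangle^{-2})$$
to each of $p'$, $p''$ and $\Im p/\Im k$. Since $\int_{g_n}\gamma\le C\eps_n^2$, we obtain \eqref{ratio}. For \eqref{derp} we compare with
$$w(k)=k-\kappa_n+\frac1\pi\int_{g_n}\frac{|w(\tau)|}{\tau-k}\,d\tau.$$
For real $k\notin g_n$ the kernels $(\tau-k)^{-2}$ and $(\tau-k)^{-3}$ have constant sign on $g_n$. So the contributions of $g_n$ to $p'$ and $p''$ are comparable to $w'-1$ and $w''$. It remains to note that $w'=|k-\kappa_n|/|w|$ and $w''=-\eps_n^2/w^3$.
\end{proof}

\subsection{Vanishing of the numerator}
We write $\|f\|_{BV}$ for the sum of the supremum of $|f|$ and the total variation of $f$. This quantity is invariant under monotone changes of variable.

\begin{lemma}\label{lem-num}
We have $|F(\kappa_n)|\le C\eps_n$, and in $U_n\setminus g_n$
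\begin{equation}\label{Aloc}
A=A_1+\frac{(k-\kappa_n)A_2+\eps_nA_3}{w},
\end{equation}
where $A_1,A_2,A_3$ are holomorphic in $U_n$ and bounded uniformly in $n,x,y$. Moreover:

{\rm (a)} $\int_{I_n}|A|\le C$, and $|A|\le C(1+\eps_n/\rho)$ whenever $\Re k\in I_n$;

{\rm (b)} on each component of $I_n\setminus g_n$ we have $\|A/p'\|_{BV}\le C$, and on the part of it where $|w|\ge\delta_0\eps_n$ we have $\|A\|_{BV}\le C(\delta_0)$.
\end{lemma}

\begin{proof}
By \eqref{s0}, $F$ and $F'$ are bounded on $U_n$. By \eqref{F}, $F$ is the value at $x_0$ of the solution whose Cauchy data at $y$ are
$$\tfrac12(T-T^{-1})\binom{-i}{i},\qquad \tfrac12(T-T^{-1})=\begin{pmatrix}i\Im a&b\\ \bar b&-i\Im a\end{pmatrix}.$$
For large $|n|$, the function $\Im a$ vanishes at some $k'=\pi n+O(1/|n|)$. By \eqref{disc}, $k'\in g_n$ and $|b(k')|^2=\Delta(k')^2-1\le C\eps_n^2$. Thus $F(k')=O(\eps_n)$, and so $F(\kappa_n)=O(\eps_n)$. For the finitely many other $n$ the bound is trivial if $\eps_n>0$. If $\eps_n=0$, then $F(\kappa_n)=0$, because either $T=\pm I$ or $\kappa_n=0$.

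Hence $F=(k-\kappa_n)F_1+\eps_nF_2$, with $F_1,F_2$ holomorphic and bounded. Also
$$e^{-i\beta p}=e^{-i\pi n\beta}\Big(\cos(\beta w\eta)-iw\,\frac{\sin(\beta w\eta)}{w}\Big),$$
where $\cos(\beta w\eta)$ and $\sin(\beta w\eta)/w$ are holomorphic and bounded in $U_n$. Inserting these in \eqref{A}, and writing $w=((k-\kappa_n)^2-\eps_n^2)/w$, we get \eqref{Aloc}.

Since $|k-\kappa_n|\le|w|+\eps_n$, this proves (a) for $|\Im k|<\delta$. For $|\Im k|\ge\delta$ we have $|\sin p|\ge ce^{|\Im p|}$. The first expression in \eqref{A}, together with \eqref{s0} and \eqref{signs}, then gives $|A|\le C$ in both half-planes.

For (b), the derivatives $A_j'$ are bounded on $I_n$. The functions $(k-\kappa_n)/w$ and $\eps_n/w$ are monotone on each side of $g_n$, and they are bounded where $|w|\ge\delta_0\eps_n$. This gives the bound on $A$. As $p'$ is convex and $p'\ge1$, we have $\|1/p'\|_{BV}\le3$, which handles $A/p'$ where $|w|\ge\eps_n$. The remaining interval has length at most $\eps_n$. There we write
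$$\frac A{p'}=\frac{wA}{\eps_n}\cdot\frac{\eps_n}{wp'}.$$
The first factor is bounded in $BV$ by \eqref{Aloc}. So is the second, because $wp'=(-1)^{n+1}\Delta'/h$ has bounded derivative and modulus $\asymp\eps_n$.
\end{proof}

\subsection{Oscillatory integrals on the real axis}
We use van der Corput's lemma \cite[Ch.~VIII]{St}: if $l\in\{2,3\}$ and the real phase $\psi$ satisfies $|\psi^{(l)}|\ge\lambda$ on an interval, then $|\int e^{i\psi}f|\le C\lambda^{-1/l}\|f\|_{BV}$ on that interval.

\begin{lemma}\label{lem-edge}
There is a constant $C_1$ with the following property. Let $\eps_n>0$ and let $\varrho>0$ satisfy
\begin{equation}\label{small}
|n|\eps_n^2\ge C_1\varrho^2(\varrho+\eps_n).
\end{equation}
If $J$ is an interval with $g_n\subset J\subset I_n$ and $|w|\le\varrho$ on $J\setminus g_n$, then for all $t>0$ and $r\ge0$
$$\Big|\int_J\mathcal F\,dk\Big|\le C(\varrho+\eps_n)^{3/2}\,(t|n|\eps_n^2)^{-1/2}.$$
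\end{lemma}

\begin{proof}
Here $n\ne0$, so $|k|\asymp|n|$ on $I_n$. On each component of $J\setminus g_n$ we take $p$ as the variable. The phase is $-tk^2+rp$, the amplitude is $A/p'$, and
$$\frac{d^2(k^2)}{dp^2}=\frac{2(p'-kp'')}{p'^3}.$$
By \eqref{derp} and \eqref{small} with $C_1$ large, we have $|kp''|\ge2p'$ and $|kp''|\ge c|n|\eps_n^2/|w|^3$. So the second derivative above has modulus at least $c|n|\eps_n^2/(\varrho+\eps_n)^3$. We conclude by Lemma \ref{lem-num}(b).

On $g_n$ we put $k=\kappa_n+\eps_n\cos\omega$, $0\le\omega\le\pi$. Up to a constant of modulus one, the integral is
$$\int_0^\pi e^{-itk^2}e^{-r\gamma}\,wA\,d\omega.$$
We have $\|wA\|_{BV}\le C\eps_n$ by \eqref{Aloc}, and $\|e^{-r\gamma}\|_{BV}\le3$ because $\gamma$ has a single critical point. The derivative of $k^2$ with respect to $\omega$ is $-2k\eps_n\sin\omega$, which has a bounded number of intervals of monotonicity. We estimate trivially within distance $(t|n|\eps_n)^{-1/2}$ of $0$ and $\pi$, and integrate by parts elsewhere. This gives $C\eps_n(t|n|\eps_n)^{-1/2}$, which is within the stated bound.
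\end{proof}

\begin{lemma}\label{lem-cell}
If $t\ge1$ and $I_n\subset[k_*-D,k_*+D]$, then $|\int_{I_n}\mathcal F\,dk|\le C(D)\,t^{-1/3}$.
\end{lemma}

\begin{proof}
For a small fixed $\delta_0$, the number $\varrho=\delta_0\eps_n$ satisfies \eqref{small} whenever $\eps_n>0$. So $g_n$ and the set $\{|w|\le\delta_0\eps_n\}$ together contribute $O(t^{-1/2})$.

On the two remaining intervals $\|A\|_{BV}\le C$, and the phase is $t\psi$ with $\psi=-k^2+2k_*p$. By \eqref{signs}, $\psi''=-2+2k_*p''$ is monotone. The at most four intervals on which $|\psi''|\ge1$ contribute $O(t^{-1/2})$. Elsewhere $2k_*p''\ge1$. For any $L>0$, formula \eqref{herg} gives
$$p''(k)\le\frac2\pi\int_k^\infty\frac{\gamma(\tau)\,d\tau}{(\tau-k)^3}\le\frac L3\,p'''(k)+\frac{2}{\pi L^3}\int_k^\infty\gamma.$$
By \eqref{mass} and $|k-k_*|\le D$, we have $k_*\int_k^\infty\gamma\le C(D)$. Taking $L=L(D)$ large, we obtain $\psi'''=2k_*p'''\ge3/(2L)$. These last intervals therefore contribute $O(t^{-1/3})$.
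\end{proof}

\subsection{The contribution of a remote gap}
Let $L_n$ be the integral of $\mathcal F$ along a small clockwise loop around $g_n$. By \eqref{Aloc}, $L_n=0$ if $\eps_n=0$. Put $d_n=\kappa_n-k_*$.

\begin{lemma}\label{lem-loop}
There is a constant $D_0$ such that, if $d_n\ge D_0$,
$$|L_n|\le C\min\big\{(nd_n)^{-1/2},\ t^{-1/2}n^{-1/4}d_n^{-3/4}\big\}.$$
\end{lemma}

\begin{proof}
We may assume $\eps_n>0$. Let $\varrho=C_2\,\eps_n(\kappa_n/d_n)^{1/2}$, where $C_2\ge2$ is a large constant and $D_0$ is chosen after $C_2$. Then
$$2\eps_n\le\varrho\le CC_2(nd_n)^{-1/2},\qquad n\eps_n^2\asymp C_2^{-2}d_n\varrho^2.$$
For $D_0$ large, $\varrho$ is small and \eqref{small} holds. Suppose that $|\Re k-\kappa_n|\le\varrho\le|k-\kappa_n|$. Then $\rho\ge\varrho/2$, so $|A|\le C$. By \eqref{ratio},
$$0\le k_*\Big(\frac{\Im p}{\Im k}-1\Big)\le C\Big(\frac{d_n}{C_2^2}+\frac1n\Big)\le\frac{d_n}4.$$
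Consequently
\begin{equation}\label{two}
\frac{d_n}2\le\Re k-k_*\frac{\Im p}{\Im k}\le2d_n.
\end{equation}

If $td_n\varrho\le1$, we integrate on the circle $|k-\kappa_n|=\varrho$. There $|\mathcal F|\le C$ by \eqref{mod} and \eqref{two}, so $|L_n|\le C\varrho$.

If $td_n\varrho\ge1$, we deform the loop into the segment $[\kappa_n-\varrho,\kappa_n+\varrho]$ and the two vertical half-lines below its endpoints. This is allowed because $|\mathcal F|\le Ce^{-td_n|\Im k|}$ on these half-lines and, far from the axis, between them. The half-lines contribute $O(1/(td_n))$. By Lemma \ref{lem-edge}, the segment contributes at most $C\varrho^{3/2}(tn\eps_n^2)^{-1/2}\le C(\varrho/(td_n))^{1/2}$.

In both cases $|L_n|\le C\min\{\varrho,(\varrho/(td_n))^{1/2}\}$, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem-asym}
For $n\ge\max(1,r)$,
\begin{align*}
\frac{L_n}{2\pi}=-\frac{e^{-it(\pi^2n^2+V_0)}}{2\pi n}\Big(&iJ_0(t|V_n|)\Re\big(V_ne^{i\pi n(x+y)}\big)\\
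&+|V_n|J_1(t|V_n|)\cos\pi n(x-y)\Big)+O\Big(\frac{1+r+t}{n^2}\Big).
\end{align*}
\end{lemma}

\begin{proof}
If $\eps_n=0$, then $V_n=O(1/n)$ and there is nothing to prove. Otherwise we collapse the loop onto $g_n$, where $p=\pi n\pm i\gamma$. By \eqref{A},
$$L_n=(-1)^{nm}\int_{g_n}e^{-itk^2}\Big(\frac{2(-1)^nF\cosh m\gamma}{i\sinh\gamma}-2iks(x_0,y)\sinh m\gamma\Big)dk.$$
We put $k=\kappa_n+\eps_n\cos\omega$, so that $\sinh\gamma=\eps_nh\sin\omega$. On $g_n$ we have $h=1+O(1/n)$, $F=O(1/n)$ and $m\gamma=O(r/n)$. Therefore
\begin{equation}\label{Ln}
L_n=-2i(-1)^{n(m+1)}\int_0^\pi e^{-itk^2}F\,d\omega+O\Big(\frac{1+r}{n^2}\Big).
\end{equation}
By Lemma \ref{lem-gap},
$$k=\pi n+\frac{V_0+|V_n|\cos\omega}{2\pi n}+O(n^{-2}),\qquad k^2=\pi^2n^2+V_0+|V_n|\cos\omega+O(n^{-1}).$$

We insert \eqref{s1} in the last expression in \eqref{F}. The leading terms add up to $\sin k\cos k\beta$. In the two integrals we may replace $k$ by $\pi n$. Both integrands then become $(-1)^{n+1}\sin\pi n(\xi-x_0)\sin\pi n(\xi-y)$. This function is $1$-periodic and vanishes at the endpoints, and the two intervals together cover a period twice. Hence
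\begin{align*}
(-1)^nF&=\frac{V_0+|V_n|\cos\omega}{2\pi n}\cos\pi n\beta-\frac{V_0\cos\pi n\beta-\Re(V_ne^{i\pi n(x_0+y)})}{2\pi n}+O(n^{-2})\\
&=\frac{(-1)^{nm}}{2\pi n}\Big(|V_n|\cos\omega\cos\pi n(x-y)+\Re\big(V_ne^{i\pi n(x+y)}\big)\Big)+O(n^{-2}).
\end{align*}
We substitute this in \eqref{Ln} and use
\begin{equation}\label{bessel}
\int_0^\pi e^{-iz\cos\omega}d\omega=\pi J_0(z),\qquad\int_0^\pi e^{-iz\cos\omega}\cos\omega\,d\omega=-i\pi J_1(z).\qedhere
\end{equation}
\end{proof}

\subsection{The end of the proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Let $D=D_1(1+t^{-1/2})$, where $D_1\ge D_0$ is a large constant. Let $c_{n_1}$ be the last of the points $c_n$ below $k_*-D$, and $c_{n_2}$ the first above $k_*+D$. For large $\nu$ we split \eqref{stone} at these two points. Below, $o(1)$ tends to zero as $\nu\to\infty$, locally uniformly in $(x,y)$.

On $[-c_\nu,c_{n_1}]$ we push the contour upwards onto the two vertical half-lines through the endpoints. By \eqref{mod}, \eqref{ratio} and Lemma \ref{lem-num}(a), we have $|\mathcal F|\le Ce^{-2t(k_*-\Re k)\Im k}$ there. This part is $O(1/(tD))+o(1)$, and $1/(tD)\le Ct^{-1/2}$.

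The interval $[c_{n_1},c_{n_2}]$ consists of $O(D)$ cells $I_n$. If $t\le1$, it contributes $O(t^{-1/2})$ by Lemma \ref{lem-num}(a). If $t\ge1$, it contributes $O(t^{-1/3})$ by Lemma \ref{lem-cell}.

On $[c_{n_2},c_\nu]$ we push the contour downwards through the bands, which leaves a loop around each gap. At distance at least $\delta$ from the gaps, and for $\Re k\ge c_{n_2}$, inequality \eqref{ratio} gives $k_*(\Im p/\Im k-1)\le C$. So for $D_1$ large we have $|\mathcal F|\le Ce^{-t(\Re k-k_*)|\Im k|}$ at such points of the lower half-plane. The two half-lines again contribute $O(t^{-1/2})+o(1)$. Altogether,
\begin{equation}\label{sumL}
K_t^\nu=\frac1{2\pi}\sum_{n_2<n\le\nu}L_n+O\big(t^{-1/2}+t^{-1/3}\big)+o(1).
\end{equation}

Fix a constant $C_3\geq1$ such that $N'=C_3N$ exceeds $n_2$ and $r$. We divide the sum in \eqref{sumL} into three parts. By Lemma \ref{lem-loop}, the terms with $n\le N'$ and $\kappa_n\le2k_*$ add up to at most
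$$Ct^{-1/2}k_*^{-1/4}\sum_{D_0\le d_n\le k_*}d_n^{-3/4}\le Ct^{-1/2}.$$
If $n\le N'$ and $\kappa_n>2k_*$, then $d_n\asymp n\ge c(1+k_*)$, and the same lemma gives $|L_n|\le C\langle t\rangle^{-1/2}/n$. Since $N'/(1+k_*)\le C(1+t)(t^2+t^{-1})$, these terms add up to at most
$$C\langle t\rangle^{-1/2}\log(2+t+t^{-1})\le C\big(t^{-1/2}+t^{-1/3}\big).$$
For $n>N'$ we use Lemma \ref{lem-asym}. The errors add up to at most $C(1+r+t)/N\le C\langle t\rangle^{-1}$. Since $V_{-n}=\overline{V_n}$, the main terms are the terms of \eqref{S} with $N'<|n|\le\nu$.

Finally, $|J_0(z)|+|J_1(z)|\le C\langle z\rangle^{-1/2}$ and $V_n$ is bounded. So the terms of \eqref{S} with $N<|n|\le N'$ add up to $O(\langle t\rangle^{-1/2})$. As $\nu\to\infty$, $K_t^\nu$ tends to $K_t$ in the sense of distributions, and the partial sums of \eqref{S} converge in $L^2_{\rm loc}$. This proves the theorem.
\end{proof}

\section{Proof of Theorems \ref{thm-reg} and \ref{thm-comb}}\label{sec-arith}

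We write $e(\xi)=e^{2\pi i\xi}$ and $\theta=\pi t/2$, with $t>0$. The norm of $e^{-itH}$ from $L^1$ to $L^\infty$ is $\|K_t\|_{L^\infty}$. Put $\Theta_0(z)=zJ_0(t|z|)$, $\Theta_1(z)=|z|J_1(t|z|)$, and
$$f_l(\xi)=\sum_{n\ne0}\frac{\Theta_l(V_n)}{|n|}\,e(-\theta n^2+n\xi),\qquad l=0,1.$$
On the square $0\le x\pm y\le2$, the index $N$ is bounded. There $K_t$ differs by a bounded function from a nonzero multiple of $if_0(\frac{x+y}2)+f_1(\frac{x-y}2)$. By Fubini's theorem,
\begin{equation}\label{nec}
K_t\in L^\infty(\R^2)\quad\Longrightarrow\quad f_0,f_1\in L^\infty(\R/\Z).
\end{equation}
We recall that $J_0$ and $J_1$ have no common zero, and that the Fej\'er means of a bounded function are uniformly bounded.

\subsection{The regularity of the potential}

\begin{proof}[Proof of Theorem \ref{thm-reg}]
(i) We have $|\Theta_l(V_n)|\le Ct^{-1/3}|V_n|^{2/3}$, so \eqref{disp} follows from Theorem \ref{thm-main}. Suppose that $|V|(I)\le C|I|^\delta$, where we may take $\delta<1$. Integrating the Fej\'er kernel of order $2M$ against $|V|\otimes|V|$ gives $\sum_{|n|\le M}|V_n|^2\le CM^{1-\delta}$. By H\"older's inequality, $\sum_{M<n\le2M}|V_n|^{2/3}/n\le CM^{-\delta/3}$, which is summable over dyadic $M$.

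(ii) Let $V^a$ be the atomic part of $V$. The sequence $V^a_n$ is almost periodic and not identically zero. Since $\theta$ is rational, the sequences $e(-\theta n^2)\Theta_l(V_n^a)$ are almost periodic, and one of them is not identically zero. That one has a nonzero Fourier--Bohr coefficient. By Wiener's lemma, $|V_n-V_n^a|$ tends to zero in Ces\`aro mean, and $\Theta_l$ is locally Lipschitz. So for some $l$ and $\xi_0$,
$$\frac1{2M}\sum_{|n|\le M}\Theta_l(V_n)\,e(-\theta n^2+n\xi_0)\longrightarrow\mu\ne0.$$
By partial summation, the Fej\'er mean of order $M$ of $f_l$ at $\xi_0$ is $(2\mu+o(1))\log M$. We conclude by \eqref{nec}.

(iii) The sequence $V_n=1/\log(2+|n|)$ is even, convex for $n\ge0$, and tends to zero. It is therefore the sequence of Fourier coefficients of an integrable function \cite[Ch.~I.4]{Ka}. At $t=2/\pi$ we have $\theta=1$. The coefficients of $f_0$ are then positive for large $|n|$, and their sum diverges. So the Fej\'er means of $f_0$ at $0$ are unbounded.
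\end{proof}

\subsection{The upper bound for the comb}
From now on $V_n=\alpha$. We use Weyl's inequality \cite[Ch.~3]{Mo}: if $|\theta-a/q|\le q^{-2}$ with $(a,q)=1$, then the sum of $e(\pm\theta n^2+n\xi)$ over an interval of at most $M$ integers is
$$O\big(Mq^{-1/2}+\sqrt{(M+q)\log2q}\,\big),$$
uniformly in $\xi$. Let $\theta$ be irrational, let $M$ be a power of $2$, and choose $j$ with $q_j\le M<q_{j+1}$. By partial summation,
$$\Big|\sum_{M<|n|\le2M}\frac{e(-\theta n^2+n\xi)}{|n|}\Big|\le C\Big(q_j^{-1/2}+\sqrt{\frac{\log2M}{M}}\Big).$$
Each $j$ corresponds to at most $1+\log_2q_{j+1}$ values of $M$, and $\sum q_j^{-1/2}\le C$. Hence $|S_t|\le C\langle t\rangle^{-1/2}(1+\mathcal B(\theta))$. With Theorem \ref{thm-main}, this proves \eqref{combbound}.

\subsection{The necessity of the arithmetic condition}
Rational $\theta$ are covered by Theorem \ref{thm-reg}(ii). Let $\theta$ be irrational and suppose that $K_t$ is bounded. By \eqref{nec} and complex conjugation, the function
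$$f(\xi)=\sum_{n\ne0}\frac{e(\theta n^2+n\xi)}{|n|}$$
is bounded. We must show that $\mathcal B(\theta)<\infty$. By a \emph{density} we mean a nonnegative trigonometric polynomial on $\R/\Z$ with integral $1$.

\begin{lemma}\label{lem-step}
Let $q=q_j$ be large, let $Q=q_{j+1}$, and suppose $\log Q\ge q^{1/4}$. For every density $\varphi$ of degree at most $q^{1/10}$ there is a density $\tilde\varphi$ of degree at most $Q^{1/2}$ such that
$$\Re\int f\tilde\varphi\ge\Re\int f\varphi+c\,\frac{\log Q}{\sqrt q}-C(1+\|f\|_{L^\infty})\,q^{-1/3},$$
with absolute constants $c,C>0$.
\end{lemma}

\begin{proof}
Let $a/q$ be the convergent, so that $|\theta-a/q|\le1/(qQ)$. Denote by $\mathbb E$ the average over the $q$ points $\xi\in q^{-1}\Z/\Z$. On these points put
$$u(\xi)=(2q)^{-1/2}\sum_{n\bmod q}e(an^2/q+n\xi).$$
The bound for Gauss sums gives $|u|\le1$. For an integer $l$, orthogonality gives
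\begin{gather*}
\mathbb E[u\,e(l\xi)]=\frac{e(al^2/q)}{\sqrt{2q}},\qquad
\mathbb E[u^2e(l\xi)]=\frac1{2q}\sum_{n\bmod q}e\Big(\frac{a(n^2+(n+l)^2)}q\Big),\\
\mathbb E[|u|^2e(l\xi)]=\frac1{2q}\sum_{n\bmod q}e\Big(\frac{a(n^2-(n+l)^2)}q\Big).
\end{gather*}
The first two are $O(q^{-1/2})$. The third equals $1/2$ for $l=0$ and vanishes for $0<|l|<q/2$.

The numbers $\varphi_n=\int\varphi(\xi)e(n\xi)\,d\xi$ satisfy $\sum|\varphi_n|\le3q^{1/10}$. Let $\sigma$ be the positive measure $g\mapsto\mathbb E[\varphi(1+\Re u)g]$, and let $\sigma_n=\int e(n\xi)\,d\sigma$. The sequence $\sigma_n$ is $q$-periodic. Using $(\Re u)^2=\frac12|u|^2+\frac12\Re u^2$, the identities above yield
\begin{equation}\label{sig}
\sigma_n=\varphi_n+O(q^{-2/5})\quad(|n|\le q/2),\qquad \Re\int u\,d\sigma=\frac14+O(q^{-2/5}).
\end{equation}
Let $M=\lfloor Q^{1/2}\rfloor$, and let $\tilde\varphi$ be the convolution of $\sigma/\sigma_0$ with the Fej\'er kernel of order $M$. Then
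$$\sigma_0\int f\tilde\varphi=\sum_{0<|n|<M}\Big(\frac1{|n|}-\frac1M\Big)e(\theta n^2)\,\sigma_n.$$
By \eqref{sig}, the terms with $|n|\le q/2$ add up to $\int f\varphi+O(q^{-2/5}\log q)$.

In the other terms we replace $\theta$ by $a/q$, with total error $O(1/q)$. The sequence $e(an^2/q)\sigma_n$ is $q$-periodic, and its mean is $\sqrt{2/q}\int u\,d\sigma$. The sum of its moduli over a period is $O(q^{3/5})$. By partial summation, these terms add up to
$$2\sqrt{2/q}\,\Big(\int u\,d\sigma\Big)\sum_{q/2<n<M}\Big(\frac1n-\frac1M\Big)+O(q^{-2/5}).$$
For large $q$ the last sum is at least $\frac13\log Q$. We conclude by \eqref{sig}, using $\sigma_0=1+O(q^{-2/5})$ and $|\int f\tilde\varphi|\le\|f\|_{L^\infty}$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm-comb}]
Suppose that $\mathcal B(\theta)=\infty$. The indices with $\log q_{j+1}<q_j^{1/4}$ contribute at most $\sum q_j^{-1/4}<\infty$ to $\mathcal B(\theta)$. List the other indices in increasing order and keep every second one, in such a way that $\sum q_j^{-1/2}\log q_{j+1}$ still diverges over the indices kept. If $j<j'$ are consecutive among those kept, then $q_{j'}\ge\exp(q_{j+1}^{1/4})$. So $q_{j+1}^{1/2}\le q_{j'}^{1/10}$ when $j$ is large.

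Starting from $\varphi=1$ at a large index, we can therefore apply Lemma \ref{lem-step} repeatedly. Since $\sum q_j^{-1/3}<\infty$, we obtain densities for which $\Re\int f\varphi\to\infty$. This contradicts the boundedness of $f$.
\end{proof}

\section{Appendix: Strichartz estimates}

\begin{proof}[Proof of Theorem \ref{thm-str}]
For $M$ a power of $2$, let
$$B_M(t)=\sum_{l=0,1}\ \sup_\xi\Big|\sum_{M<|n|\le2M}\frac{\Theta_l(V_n)}{|n|}\,e^{-i\pi^2n^2t}e(n\xi)\Big|.$$
We claim that $\|B_M\|_{L^4(I)}\le CM^{-1/4}$ on every interval $I$ of length $1$. By \eqref{bessel} and Minkowski's inequality, it is enough to treat
$$P(t,\xi)=\sum_{M<n\le2M}z_ne^{-it\lambda_n}e(n\xi),\qquad |z_n|\le C/M,\qquad\lambda_n=\pi^2n^2+O(1),$$
where $z_n$ and the real numbers $\lambda_n$ do not depend on $t$. Weyl's differencing gives
$$\sup_\xi|P(t,\xi)|^2\le\sum_{|h|<M}\Big|\sum_nz_{n+h}\overline{z_n}\,e^{-it(\lambda_{n+h}-\lambda_n)}\Big|.$$
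The term $h=0$ is $O(1/M)$. For $h\ne0$, each unit interval contains a bounded number of the frequencies $\lambda_{n+h}-\lambda_n$. By almost orthogonality, the inner sum then has $L^2(I)$ norm $O(M^{-3/2})$. Summing over $h$ proves the claim.

In \eqref{S} the index $N$ is a power of $2$ and $N\ge\max(1,t^2)$. Theorem \ref{thm-main} thus gives
$$\|K_t\|_{L^\infty}\le C\Big(t^{-1/2}+t^{-1/3}+\sum_{M\ge\max(1,t^2)}B_M(t)\Big),\qquad t>0.$$
The last sum has $L^4(j,j+1)$ norm at most $C\langle j\rangle^{-1/2}$. In particular it is finite almost everywhere. Moreover, the function $t\mapsto\|K_t\|_{L^\infty}$ has weak $L^2$ norm at most $C\langle j\rangle^{-1/3}$ on $(j-1,j+1)$, for every $j\in\Z$. The weak Young inequality gives
$$\Big\|\int e^{-i(t-s)H}G(s)\,ds\Big\|_{L^4((j,j+1),L^\infty)}\le C\sum_{l\in\Z}\langle j-l\rangle^{-1/3}\|G\|_{L^{4/3}((l,l+1),L^1)}.$$
Convolution with $\langle j\rangle^{-1/3}$ maps $\ell^{6/5}$ to $\ell^6$. The $TT^*$ argument now yields \eqref{str}.
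\end{proof}

\begin{thebibliography}{99}

\bibitem{AGHH} S. Albeverio, F. Gesztesy, R. H\o egh-Krohn and H. Holden, \emph{Solvable models in quantum mechanics}, 2nd ed., AMS Chelsea, 2005.

\bibitem{AS} K. Ammari and M. Sabri, Dispersion for Schr\"odinger operators on regular trees, \emph{Anal. Math. Phys.} 12 (2022), no. 56; arXiv:2009.03153.

\bibitem{BI} V. Banica and L. I. Ignat, Dispersion for the Schr\"odinger equation on the line with multiple Dirac delta potentials and on delta trees, \emph{Anal. PDE} 7 (2014); arXiv:1211.7281.

\bibitem{Cai} K. Cai, Dispersion for Schr\"odinger operators with one-gap periodic potentials on $\R^1$, \emph{Dyn. Partial Differ. Equ.} 3 (2006).

\bibitem{CU} F. Chamizo and A. Ubis, Some Fourier series with gaps, \emph{J. Anal. Math.} 101 (2007).

\bibitem{Cu} S. Cuccagna, On dispersion for Schr\"odinger equation with periodic potential in 1D, \emph{Comm. Partial Differential Equations} 33 (2008).

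\bibitem{DFY} D. Damanik, J. Fillman and G. Young, Optimal dispersion for discrete periodic Schr\"odinger operators, preprint, 2025.

\bibitem{DDL} R. Duboscq, \'E. Durand-Simonnet and S. Le Coz, Dispersion for the Schr\"odinger equation on the line with short-range array of delta potentials, arXiv:2603.05098.

\bibitem{ET} M. B. Erdo\u gan and N. Tzirakis, \emph{Dispersive partial differential equations}, Cambridge University Press, 2016.

\bibitem{Fi} N. E. Firsova, On the time decay of a wave packet in a one-dimensional finite band periodic lattice, \emph{J. Math. Phys.} 37 (1996).

\bibitem{HM} R. O. Hryniv and Ya. V. Mykytyuk, 1-D Schr\"odinger operators with periodic singular potentials, \emph{Methods Funct. Anal. Topology} 7 (2001).

\bibitem{Ka} Y. Katznelson, \emph{An introduction to harmonic analysis}, 3rd ed., Cambridge University Press, 2004.

\bibitem{Ko1} E. Korotyaev, The propagation of the waves in periodic media at large time, \emph{Asymptot. Anal.} 15 (1997).

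\bibitem{Ko2} E. Korotyaev, Characterization of the spectrum of Schr\"odinger operators with periodic distributions, \emph{Int. Math. Res. Not.} (2003), no. 37.

\bibitem{MO} V. A. Marchenko and I. V. Ostrovskii, A characterization of the spectrum of the Hill operator, \emph{Math. USSR Sb.} 26 (1975).

\bibitem{Mo} H. L. Montgomery, \emph{Ten lectures on the interface between analytic number theory and harmonic analysis}, CBMS 84, AMS, 1994.

\bibitem{RS} T. Rivoal and S. Seuret, Hardy--Littlewood series and even continued fractions, \emph{J. Anal. Math.} 125 (2015).

\bibitem{St} E. M. Stein, \emph{Harmonic analysis}, Princeton University Press, 1993.

\end{thebibliography}

\end{document}
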